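# Every unitary representation with non-trivial $(\mathfrak g,K)$-cohomology is automorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_{\mathbb R}$ be a connected semisimple Lie group with finite center, and let $\pi$ be an irreducible unitary representation with non-trivial $(\mathfrak g,K)$-cohomology for some finite-dimensional coefficient module. We prove that $\pi$ occurs in $L^2(\Gamma\backslash G_{\mathbb R})$ for a cocompact arithmetic lattice $\Gamma$. The vanishing theorems of Vogan–Zuckerman are therefore sharp for all semisimple groups, including the exceptional ones. The proof iterates endoscopic transfer in the simple trace formula. Cancellation is excluded by a congruence modulo $2$ for the stable spectral terms.

## Introduction

For a torsion-free cocompact lattice $\Gamma\subset G_{\mathbb R}$ and an irreducible finite-dimensional representation $V$, Matsushima's formula [BW] reads
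$$H^*(\Gamma,V^*)=\bigoplus_\pi m(\Gamma,\pi)\,H^*(\mathfrak g,K;\pi\otimes V^*),$$
where $m(\Gamma,\pi)$ is the multiplicity of $\pi$ in $L^2(\Gamma\backslash G_{\mathbb R})$. Vogan and Zuckerman [VZ] showed that the representations which can contribute are the modules $A_{\mathfrak q}(\mu)$, and computed their cohomology. This leaves the global question of which of them contribute for some $\Gamma$.

Discrete series always do [DW]. Other cases have been obtained from theta series [BW, Li], totally geodesic cycles [MR] and functorial lifts [LSw]. For classical groups one can also use the endoscopic classification [A3], as in [BC]. The choice of $\Gamma$ matters, since some modules are absent from all congruence quotients of certain unitary groups [C].

Another approach is the principle of Burger–Sarnak [BS, BLS] that restriction and induction preserve the automorphic dual. It motivated the branching laws for cohomological representations of $\mathrm O(1,n+1)$ by Speh–Venkataramana [SV] and Weiske [We], which were our starting point. This principle produces only limits of automorphic representations, so it proves occurrence only for isolated representations that can be reached from a suitable subgroup (see [B]).

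Arthur's conjectures [A2], with the packets of Adams–Johnson [AJ], suggest that every $A_{\mathfrak q}(\mu)$ occurs. To our knowledge this was open in general, in particular for the exceptional groups.

### Main results

**Theorem A.** *Let $G_{\mathbb R}$ be a connected semisimple Lie group with finite center. Let $\pi$ be an irreducible unitary representation with $H^*(\mathfrak g,K;\pi\otimes V^*)\ne0$ for some finite-dimensional $V$. Then $m(\Gamma,\pi)>0$ for some cocompact lattice $\Gamma$.*

A single commensurability class suffices for all $\pi$.

**Theorem B.** *Let $G_{\mathbb R}$ be the group of real points of a simply connected semisimple algebraic group. Let $F=\mathbb Q(\sqrt7)$, with real places $v_0,v_1$. There is an $F$-group $\mathbf G$ with $\mathbf G(F_{v_0})=G_{\mathbb R}$ and $\mathbf G(F_{v_1})$ compact, such that every $\pi$ as in Theorem A is the $v_0$-component of an automorphic representation of $\mathbf G$ which is trivial at $v_1$.*

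For fixed $V$ there are only finitely many $\pi$. Intersecting the corresponding lattices gives the following.

**Corollary C.** *If $G_{\mathbb R}$ is linear, then for each $V$ there is a torsion-free cocompact lattice $\Gamma$ such that every cohomological representation with coefficients $V$ contributes to $H^*(\Gamma,V^*)$. Thus $\Gamma$ has cohomology in every degree allowed by [VZ], and in the Hermitian case in every Hodge type allowed by [VZ].*

### Method of proof

Let $L$ be the Levi factor of $\mathfrak q$. The representation we seek should be the functorial lift of an automorphic character of $L$. In general $L$ is not an endoscopic group, but it can be reached by a chain of endoscopic groups and central extensions. The difficulty is that the stable trace formulas of the intermediate groups have no positivity. Unknown automorphic forms with the same Hecke eigenvalues could cancel the desired term.

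We use integrality in place of positivity. The trace formula has the shape
$$\text{automorphic term}=\text{stable term}+\sum_{\kappa\neq1}\text{endoscopic term}_\kappa ,$$
and the left side is $2$-adically integral. For a simply connected group, the lift of our character appears in $2^k-1$ endoscopic terms, for some $k\ge1$. By induction it appears in each with denominator exactly $2^k$, and all unknown contributions have smaller denominators. Since $2^k-1$ is odd, the stable term also has denominator $2^k$, and so it is non-zero. The simplest instance is the stable multiplicity $\frac12$ of Labesse–Langlands [LL].

The argument determines the archimedean stable character modulo $2$, which suffices to detect each $A_{\mathfrak q}(\mu)$. We use the ordinary fundamental lemma, but no weighted fundamental lemma and no classification of automorphic representations.

### Structure of this article

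Section 1 constructs the groups used in the induction. Section 2 collects the trace formula input. Section 3 restricts the possible endoscopic contributions by unitarity at one place. The congruence is proved in Section 4. Section 5 shows how to recognize $A_{\mathfrak q}(\mu)$ modulo $2$, and Section 6 proves the main theorems.

### Notation

We write $\mathbb A$ for the adeles of $F$, $\mathcal W_F$ for the Weil group, ${}^LG=\widehat G\rtimes\mathcal W_F$, $\tau(G)$ for the Tamagawa number and $D_G$ for the Weyl discriminant. We extend the $2$-adic valuation to $\mathbb C$, with valuation ring $\mathcal O$ and maximal ideal $\mathfrak m$. Roots of unity of $2$-power order and square roots of odd integers are $\equiv1\pmod{\mathfrak m}$.

## 1. Groups attached to a biquadratic extension

### 1.1. The field

The unique $2$-adic place $v_2$ of $F$ splits in $F(i)$, because $-7$ is a square in $\mathbb Q_2$. Fix an odd place $w_0$ inert in $F(i)$. Choose $d\in F$ negative at $v_0$, positive at $v_1$, a square at $v_2$, and of valuation one at $w_0$. Put
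$$E=F(i,\sqrt d),\qquad \Omega=\operatorname{Gal}(E/F)=\langle\sigma,\theta\rangle,$$
where $\sigma$ fixes $\sqrt d$ and $\theta$ fixes $i$. Then $v_2$ splits completely in $E$, the decomposition group at $w_0$ is $\Omega$, and the complex conjugations at $v_0$ and $v_1$ are $\sigma\theta$ and $\sigma$. Fix also an odd unramified place $w_1$ with Frobenius $\sigma$.

Call an $F$-torus split by $E$ *permutational* if $\sigma$ acts on its cocharacter lattice by $-1$ and $\theta$ permutes a basis. An example is the norm one torus $\mathrm U(1)$ of $F(i)/F$.

**Lemma 1.1.** *Let $Z$ be permutational.*

(i) *The restriction $H^1(\mathcal W_F,\widehat Z)\to H^1(\mathcal W_{F(i)},\widehat Z)$ is injective.*

(ii) *A class which is trivial at almost all places split in $F(i)$ is trivial.*

*Proof.* The kernel in (i) is $H^1(\langle\sigma\rangle,\widehat Z^\theta)$. It vanishes because $\widehat Z^\theta$ is a torus on which $\sigma$ acts by inversion. Over $F(i)$, the torus $Z$ is a product of copies of $\mathbb G_m$ and $\operatorname{Res}_{E/F(i)}\mathbb G_m$. The restriction of a class as in (ii) is therefore a tuple of Hecke characters which are trivial on a set of primes of density one. ∎

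### 1.2. Root data with involution

A *datum* is a root datum $(X,\Phi,Y,\Phi^\vee)$ with a positive system $\Phi^+$ and an automorphism $\theta$ preserving $\Phi^+$, with $\theta^2=1$. Let $W$ be its Weyl group.

Letting $\sigma$ act by $-1$, we obtain an $F$-torus $T$ with cocharacter lattice $Y$. It is anisotropic at $w_0$ and $w_1$, and $\widehat T^\Omega$ is a finite group of exponent at most $2$. Correcting the action by $W$ so that it preserves $\Phi^+$ gives a pinned quasi-split $F$-group $G$, which contains $T$ [K1, Corollary 2.2]. We denote the datum by $G$ as well. Since $\Omega$ is a decomposition group, the Hasse principle holds for $G$, and [K3] gives
$$\tau(G)=|Z(\widehat G)^\Omega|. \tag{1.1}$$

We call $G$ *separated* if $\mathbb Z\Phi^\vee$ has a $\theta$-stable complement in $Y$. Then $G_{\rm der}$ is simply connected, $G$ is a semidirect product of $G_{\rm der}$ and a torus, and $Z(\widehat G)$ is the dual of this torus.

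Let $\widehat L\subset\widehat G$ be a connected reductive subgroup containing $\widehat T$ whose set of roots is $\theta$-stable. It defines a *subdatum* $L$ with the same torus and with positive system $\Phi_L\cap\Phi^+$. We fix a pinning of each $\widehat L$, taking the induced one for standard Levi subgroups.

An *embedding* is an $L$-homomorphism $\varphi:{}^LL\to{}^LG$ extending the inclusion, taken up to $Z(\widehat L)$-conjugacy. Its image is $\widehat L\mathcal N$, where $\mathcal N$ consists of the elements $g\rtimes w$ which normalize $\widehat T$ and act on it as $w$ acts on the dual of $T$. On $\mathcal W_E$, an embedding is given by an $\Omega$-equivariant homomorphism
$$\varphi_E:\mathcal W_E\to Z(\widehat L),$$
which is bounded because $\sigma$ acts by inversion. We also write $\varphi_E$ for the corresponding automorphic character of $L(\mathbb A_E)$.

### 1.3. Endoscopic groups and central extensions

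Let $G$ be separated and let $1\ne\kappa\in\widehat T^\Omega/Z(\widehat G)^\Omega$. The connected centralizer of $\kappa$ defines a subdatum $H_\kappa$, which is an elliptic endoscopic group. As $Z(\widehat G)$ is connected, there is an embedding $\xi_\kappa:{}^LH_\kappa\to{}^LG$ [L1, Proposition 1].

We may take $\xi_\kappa$ unramified at $v_2$. Indeed, its ramification there is cancelled by a local homomorphism into a finite $\Omega$-stable subgroup of $Z(\widehat H_\kappa)$. By the Grunwald–Wang theorem, which has no special case since $i\in E$, there is a global homomorphism over $E$ with this component at one place above $v_2$ and trivial components at the other three. We twist $\xi_\kappa$ by its corestriction.

For any datum $H$, define a separated datum $H^\flat$ by
$$Y^\flat=\mathbb Z\Phi_H^\vee\oplus Y,\qquad \operatorname{pr}:Y^\flat\to Y,\quad (a,y)\mapsto a+y,$$
with coroots $(\alpha^\vee,0)$ and roots $\alpha\circ\operatorname{pr}$. This gives a central extension
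$$1\to Z\to H^\flat\xrightarrow{\ \operatorname{pr}\ }H\to1$$
by a permutational torus with cocharacter lattice $\mathbb Z\Phi_H^\vee$. Dually, ${}^LH\subset{}^LH^\flat$ and $\widehat H^\flat/\widehat H=\widehat Z$.

Now fix a semisimple simply connected datum $G^*$. Let $\mathcal F$ be the family obtained from $G^*$ by repeatedly passing from a separated group $G$ to the groups $H_\kappa$ and $H_\kappa^\flat$. It is finite, since the number of roots decreases. Fix a finite set $\Sigma\ni w_0,w_1$ of **odd** finite places such that $E$ and all the $\xi_\kappa$ are unramified outside $\Sigma\cup\infty$. Outside $\Sigma$ we use the hyperspecial subgroups given by the pinnings.

## 2. The simple stable trace formula

A *test measure* on $G(\mathbb A)$ is a smooth compactly supported measure $f=\bigotimes f_v$ which is $K_\infty$-finite, spherical outside $\Sigma\cup\infty$, and supported on strongly regular elliptic elements at $w_0$ and $w_1$. Orbital integrals are formed with Tamagawa measures on tori. Put
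$$\mathcal S^G(f)=\sum_\delta SO_\delta(f),$$
where $\delta$ runs over the strongly regular elliptic stable classes in $G(F)$.

We use three known results. They hold for all connected reductive groups, with the usual $z$-extensions and unitary central characters where necessary.

**(T1)** The simple trace formula [A1, §7] states that
$$\sum_{\gamma}\tau(G_\gamma)O_\gamma(f)=\sum_\Pi a(\Pi)\operatorname{tr}\Pi(f).$$
Here $\gamma$ runs over strongly regular elliptic conjugacy classes and $\Pi$ over irreducible unitary representations. The sum converges absolutely [M], and it has finitely many terms of a given infinitesimal character and level. If the infinitesimal character is regular, $a(\Pi)$ is the multiplicity $m(\Pi)$ in the discrete spectrum. This is because the other terms of Arthur's discrete part come from representations of proper Levi subgroups fixed by a non-trivial Weyl element.

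**(T2)** By [L2], [K2, Theorem 9.6] and [LS], the left side of (T1) equals
$$\tau(G)\sum_{\mathfrak e}|\operatorname{Out}(\mathfrak e)|^{-1}\mathcal S^{H}(f^H).$$
The sum is over the elliptic endoscopic data $\mathfrak e$, with groups $H$. Only the finitely many data unramified outside $\Sigma\cup\infty$ contribute. The transfers $f^H$ exist and can be taken $K_\infty$-finite [N, Wa, Sh, CD].

**(T3)** Wherever the data are unramified, in any residue characteristic, spherical measures transfer by the Satake homomorphism [N, Wa, H, LMW]. At infinity, transfer commutes with Arthur's multipliers, and its dual takes stable virtual characters to virtual characters [Sh].

Let $\mathcal U$ be the set of finite places outside $\Sigma$ which split in $F(i)$, with finitely many omitted as in the next proof. A *system* for $G$ is a tuple $\mathbf c=(\lambda,(c_u)_{u\in\mathcal U})$, consisting of an infinitesimal character of $G(F_\infty)$ and Satake parameters. Embeddings map systems to systems.

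**Lemma 2.1.** *For $G\in\mathcal F$ there is a canonical absolutely convergent expansion $\mathcal S^G(f)=\sum_{\mathbf c}\mathcal S^G_{\mathbf c}(f)$, in which multipliers and Hecke operators at $\mathcal U$ act on $\mathcal S^G_{\mathbf c}$ through $\mathbf c$. For fixed $\lambda$ and fixed finite part of $f$, only finitely many terms are non-zero. Each term is stable at $\Sigma\cup\infty$, and is a finite linear combination of irreducible characters in $f_\infty$. The identity given by* (T1) *and* (T2) *holds separately for each $\mathbf c$.*

*Proof.* This is the usual separation argument; compare [A3, §3.3]. Solving (T2) recursively writes $\mathcal S^G$ as a finite combination of spectral sides (T1), evaluated on iterated transfers. We omit from $\mathcal U$ the places where an auxiliary datum of this finite recursion ramifies. Then (T3) gives the expansion.

For given $f$, the infinitesimal characters which occur are Hermitian and have bounded real part. On this set the smooth multipliers give a self-adjoint algebra of functions which vanish at infinity, have no common zero and separate points. The Stone–Weierstrass theorem therefore separates the different $\lambda$. The finitely many systems with a given $\lambda$ are then separated by Hecke operators.

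This proves uniqueness and the last assertion. Uniqueness also shows that each term inherits stability from $\mathcal S^G$. The assertion about characters follows by induction from (T3). ∎

For $u\in\mathcal U$ we have $H^1(F_u,Z)=1$, so $H^\flat(F_u)\to H(F_u)$ is onto. Hence the map $\mathbf c\mapsto\mathbf c^\flat$ from systems for $H$ to systems for $H^\flat$ is injective.

**Lemma 2.2.** *If $f$ and $\operatorname{pr}_*f$ are test measures on $H^\flat(\mathbb A)$ and $H(\mathbb A)$, then*
$$\mathcal S^H_{\mathbf c}(\operatorname{pr}_*f)=\tau(Z)\,\mathcal S^{H^\flat}_{\mathbf c^\flat}(f).$$

*Proof.* A rational class contributing to $\mathcal S^H(\operatorname{pr}_*f)$ lifts to $H^\flat$ everywhere locally. By the Hasse principle for $Z$ it lifts rationally, and its lifts form one free $Z(F)$-orbit. The stable orbital integrals of a class and of a lift are integrals over the same variety. Unfolding gives
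$$\mathcal S^H(\operatorname{pr}_*f)=\int_{Z(F)\backslash Z(\mathbb A)}\mathcal S^{H^\flat}(z\cdot f)\,dz .$$

Each term in the expansion of the integrand is continuous in $z$, invariant under $Z(F)$, and an eigenfunction of $Z(F_u)$ for $u\in\mathcal U$. By Lemma 1.1(ii) these groups generate a dense subgroup of $Z(\mathbb A)$. So the term is constant if the eigencharacters are trivial, as they are for $\mathbf c^\flat$, and it has integral zero otherwise. Now separate the systems. ∎

## 3. Unitarity at one unramified place

Fix $u_0\in\mathcal U$ with Frobenius $\theta$ and residue cardinality $q$. The parameter $c_{u_0}$ has a representative $e\,q^\nu$, where $e\in\widehat T\rtimes\mathrm{Fr}$ has unitary $\widehat T$-component and $\nu\in(X\otimes\mathbb R)^\theta$. It is unique up to $\widehat T$ and $W^\theta$. Write $e^2=z\times\mathrm{Fr}^2$, and let $M=M(\mathbf c)$ be the subdatum with
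$$\Phi_M=\{\alpha:\alpha^\vee(z)=1\}.$$
We call $\mathbf c$ *generic* if the following hold.

- **(G1)** $\lambda$ is regular, and $c_u$ is strongly regular for a set of density one among the places split in $E$.
- **(G2)** $\Phi_M=\{\alpha:\langle\alpha,y\rangle=0\}$ for some $y\in Y^\theta$, and the stabilizer of $z$ in $W$ is $W_M$.
- **(G3)** $\langle\nu,\alpha^\vee\rangle$ is a non-zero integer for all $\alpha\in\Phi_M$.

Let $\rho_M$ be the half sum of the roots of $M$ which are positive on $\nu$. A generic system is *extremal* if $\nu=\rho_M$. We put
$$N(\mathbf c)=|Z(\widehat M)^\Omega|.$$
Genericity and extremality are unchanged under $\mathbf c\mapsto\mathbf c^\flat$.

**Lemma 3.1.** *Let $\mathbf c$ be a generic system for $G$.*

(i) *If an embedding ${}^LL\to{}^LG$ maps $\mathbf c'$ to $\mathbf c$, then $\mathbf c'$ is generic. If $\mathbf c'$ is extremal, then so is $\mathbf c$, and $M(\mathbf c')=M(\mathbf c)$ up to $W^\theta$.*

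(ii) *If the spherical representation with parameter $c_{u_0}$ is unitary, then $\mathbf c$ is extremal.*

*Proof.* By (G3), $\nu-\rho_M$ is dominant for $M$. For a $W$-invariant inner product this gives
$$(\nu,\nu)\ge(\nu,\rho_M)\ge(\rho_M,\rho_M), \tag{3.1}$$
and the outer terms are equal only if $\nu=\rho_M$.

(i) After conjugation, the two systems have the same $\nu$, and their elements $z$ differ by an element of $Z(\widehat L)$. Hence $M'=M(\mathbf c')$ has roots $\Phi_M\cap\Phi_L$, and (G1)–(G3) are inherited. If $\nu=\rho_{M'}$ and $M'\ne M$, then $(\nu,\nu)=(\nu,\rho_{M'})<(\nu,\rho_M)$, contrary to (3.1).

(ii) We use unitary parabolic reduction, as in [T]. By (G2), $M$ is a Levi subgroup of $G$ over $F_{u_0}$. Its spherical representation $\Pi_M$ with parameter $eq^\nu$ is the image of the long intertwining operator of $M$.

The rank one operators for roots outside $M$ are bijective, since $\alpha^\vee(z)\neq1$ for all these roots. Composing with them identifies $\operatorname{Ind}_M^G\Pi_M$ with the image of the long operator of $G$ on a principal series for which $\nu$ is dominant. The inducing character is regular by (G2) and (G3), so this image is irreducible. It is the given unitary representation.

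In particular, some element of $W^\theta$ carries $eq^\nu$ to $eq^{-\nu}$. This element fixes $z$, so it lies in $W_M$, and $\Pi_M$ is Hermitian. The induced Hermitian form is definite, so $\Pi_M$ is unitary. Boundedness of its spherical function forces $\nu$ into the convex hull of $W_M\rho_M$. Now (3.1) gives $\nu=\rho_M$. ∎

## 4. Stable characters modulo 2

### 4.1. Characters near the identity

Put
$$\mathcal X_G=T(F_{w_0})\times\prod_{v\in\Sigma\cup\infty,\ v\ne w_0}(T/W)(F_v).$$
Its strongly regular points are the stable classes at the places in $\Sigma\cup\infty$, with a chosen representative in $T$ at $w_0$. For a subdatum $L$, let $\iota_*$ denote summation over the fibres of $\mathcal X_L\to\mathcal X_G$.

We consider only points which are strongly regular, elliptic at $w_1$, and *small*, that is, in a fixed neighbourhood of the identity. These neighbourhoods are chosen successively on $\mathcal F$, starting with the groups having fewest roots. We require that Lemma 4.1(ii) below holds, that preimages in $\mathcal X_{H_\kappa}$ of small points are small, and that small points of $\mathcal X_H$ have small lifts to $\mathcal X_{H^\flat}$. The neighbourhoods do not depend on $u_0$ or on a system.

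A *cell* is a set $C=\prod_{w\in\Sigma}t_wJ_w$ of such elements, no two of them stably conjugate. Here $J_w$ is an open pro-$p$ subgroup of the maximal torus containing $t_w$, and $p$ is the residue characteristic of $w$. Choose a smooth measure $f_C$, with compact strongly regular support, whose integral against any locally constant class function is the mean of that function over $C$.

We complete $f_\infty\otimes f_C$ by unit elements at the other places. Then $\mathcal S^G_{\mathbf c}$ becomes a stable virtual character $\Theta$ of $G(F_\infty)$. Let $s_G(\mathbf c)$ be the generalized function on $\mathcal X_G$ whose mean over $C$ is $|D_G|_\infty^{1/2}\Theta$. Define $m_G(\mathbf c)$ in the same way from
$$\sum_{\mathbf c(\Pi)=\mathbf c}m(\Pi)\operatorname{tr}\Pi .$$
It depends on representatives of the stable classes, which we fix arbitrarily.

For $\gamma_\infty=\exp X$, these means are locally finite sums $\sum_\ell n_\ell e^{\ell(X)}$ over linear forms $\ell$ on a Cartan subalgebra. We call such a generalized function *integral* if all $n_\ell$ lie in $\mathcal O$, for all cells. Congruence modulo $\mathfrak m$ is likewise defined coefficientwise.

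Subdividing a cell introduces only odd denominators, so both notions can be tested on arbitrarily small cells. They are preserved by $\iota_*$, and they can be tested after pulling back from $\mathcal X_H$ to $\mathcal X_{H^\flat}$.

For an embedding $\varphi:{}^LL\to{}^LG$ and small $\gamma\in\mathcal X_L$, put
$$\chi_\varphi(\gamma)=\varphi_E(\gamma^{1/4}).$$
This is multiplicative under composition of embeddings. If $L=G$, then $\varphi$ is given by an automorphic character of $G$, and $\chi_\varphi$ is its restriction, because $[E:F]=4$.

For separated $G$, normalize the transfer factors of $\xi_\kappa$ by the pinning. The product of these local factors is the canonical global factor [LS, §6], and outside $\Sigma\cup\infty$ this is the normalization of (T3). Put
$$\Delta_\kappa=\prod_{v\in\Sigma\cup\infty}(\Delta_I\Delta_{II}\Delta_{III})_v\ \prod_{w\in\Sigma}|D_{H_\kappa}/D_G|_w^{1/2}.$$

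**Lemma 4.1.** (i) *$m_G(\mathbf c)$ is integral.*

(ii) *Near the identity, $\Delta_\kappa\equiv\chi_{\xi_\kappa}$.*

*Proof.* (i) Let $t\in G(F_w)$ be compact and regular. Then $\Theta_{\Pi_w}(t)=\operatorname{tr}(t\mid\Pi_w^J)$ for a small compact open subgroup $J$ normalized by $t$. This is a sum of roots of unity, so its mean over a cell lies in $\mathcal O$. At infinity, the Weyl numerator of an irreducible character has integer coefficients near the identity, since this holds for standard modules.

(ii) We use the definitions in [LS, §3]. The factors $\Delta_I$ and $\Delta_{III_1}$ are pairings with $\kappa$, so they are $\pm1$. The factor $\Delta_{III_2}$ is a character of the torus. We take the $\chi$-data trivial on asymmetric roots.

At a finite place and near the identity, $\Delta_{III_2}$ and $\chi_{\xi_\kappa}$ are trivial, and
$$\Delta_{II}(\exp X)=\prod\chi_\alpha(\alpha(X)/a_\alpha)=\pm1 .$$
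The discriminant factor is a power of $\sqrt p$ with $p$ odd. There are only finitely many classes of tori, so the neighbourhood is uniform.

At a real place, the same formulas give a sign times an exponential in $X$. The exponent is the shift of infinitesimal characters under $\xi_\kappa$, which is the differential of $\chi_{\xi_\kappa}$. ∎

**Lemma 4.2.** *If $G\in\mathcal F$ is separated and $\mathbf c$ is generic, then*
$$\tau(G)^{-1}m_G(\mathbf c)=s_G(\mathbf c)+\sum_{\kappa\ne1}\ \sum_{\xi_\kappa(\mathbf c')=\mathbf c}\iota_*\big(\Delta_\kappa\, s_{H_\kappa}(\mathbf c')\big), \tag{4.1}$$
*where $\kappa$ runs over $\widehat T^\Omega/Z(\widehat G)^\Omega$.*

*Proof.* Take the $\mathbf c$-part of (T1) and (T2) for the measure $f_C$.

Suppose that an endoscopic datum, with semisimple element $s$, is not split by $E$. For a positive density of places $u$ split in $E$, Frobenius then acts on $\widehat H$ by an outer automorphism. A parameter $c_u$ coming from $H$ therefore commutes with $s$ but does not lie in $\widehat H$. Such a $c_u$ is not strongly regular, for otherwise its centralizer would be a torus containing $s$, hence contained in $\widehat H$. By (G1), these data do not contribute.

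The decomposition group at $w_0$ is $\Omega$. Hence the global elliptic data split by $E$ are the same as the local ones split by $E_{w_0}$, with the same automorphisms. Let $t\in T(F_{w_0})$ be strongly regular. Pairs consisting of such a datum and a stable class of $H(F_{w_0})$ matching $t$ are classified by $\kappa\in\widehat T^\Omega/Z(\widehat G)^\Omega$, and $\operatorname{Out}(\mathfrak e)$ acts freely on the matching classes. This is the local form of [K2, Lemma 9.7].

The term $SO_\delta(f^H)$ is a global $\kappa$-orbital integral of $f$, so it depends only on the $\operatorname{Out}(\mathfrak e)$-orbit of $\delta$. We may therefore drop the factor $|\operatorname{Out}(\mathfrak e)|^{-1}$ and keep, for each $\kappa$, only the cell $t_{w_0}J_{w_0}\subset H_\kappa(F_{w_0})$.

Finally, take $C$ so small that the transfer factors are constant on the cells $C'$ above it. By Weyl's integration formula, $f_C$ transfers to the sum of the $f_{C'}$, weighted by the finite part of $\Delta_\kappa$. The same formula at infinity gives (4.1). ∎

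### 4.2. The congruence

A *parameter* for $G$ is an embedding $\varphi:{}^LL\to{}^LG$ of a subdatum, unramified outside $\Sigma\cup\infty$. Distinct subdata are counted separately, even if they are conjugate. Let $\mathbf c(\varphi)$ be the image of the system of the trivial representation of $L(\mathbb A)$, and put
$$A_\varphi=\iota_*\big(|D_L|_\infty^{1/2}\chi_\varphi\big).$$
This function is integral by Weyl's denominator formula. If $\mathbf c(\varphi)$ is generic, then Lemma 3.1(i) shows that it is extremal and that
$$L=M(\mathbf c(\varphi))\quad\text{up to }W^\theta. \tag{4.2}$$

Only finitely many parameters have a given system. Indeed, linear independence of Hecke characters leaves finitely many choices for $\varphi_E$, and $H^1(\Omega,Z(\widehat L))$ is finite.

**Theorem 4.3.** *Let $G\in\mathcal F$ be separated and let $\mathbf c$ be generic. If $\mathbf c$ is not extremal, then $s_G(\mathbf c)=0$. If $\mathbf c$ is extremal, then*
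$$N(\mathbf c)\,s_G(\mathbf c)\equiv\sum_{\mathbf c(\varphi)=\mathbf c}A_\varphi\pmod{\mathfrak m}. \tag{4.3}$$

*Proof.* We use induction on the number of roots.

*Step 1: both assertions hold for $H=H_\kappa$ and every system $\mathbf c'$ above $\mathbf c$.* They hold for $H^\flat$ by induction, and Lemma 2.2 gives
$$s_H(\mathbf c')\circ\operatorname{pr}=\tau(Z)\,s_{H^\flat}(\mathbf c'^\flat).$$
This settles the non-extremal case.

Let $\mathbf c'$ be extremal. By Lemma 3.1(i) we may assume $M(\mathbf c')=M$. By (G2), $M$ is standard for some $\theta$-stable positive system of $G$. Since $G$ is separated, $\mathbb Z\Phi_M^\vee$ thus has a $\theta$-stable complement in $Y$. Mapping this complement into the second summand of $Y^\flat$ splits the sequence of $\Omega$-modules
$$1\to Z(\widehat M)\to Z(\widehat M^\flat)\to\widehat Z\to1. \tag{4.4}$$
In particular $N(\mathbf c'^\flat)=\tau(Z)N(\mathbf c')$. The sequence also splits for all $W^\theta$-conjugates of $M$ contained in $H$.

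A parameter for $H^\flat$ with system $\mathbf c'^\flat$ has trivial image in $H^1(\mathcal W_F,\widehat Z)$, by Lemma 1.1(ii). It therefore comes from a parameter $\varphi$ for $H$ with system $\mathbf c'$. This $\varphi$ is unique by (4.2) and the splitting of (4.4).

The fibres defining $\iota_*$ for $H$ and $H^\flat$ are canonically in bijection, so $A_{\varphi^\flat}=A_\varphi\circ\operatorname{pr}$. Hence (4.3) descends to $H$.

*Step 2: $\mathbf c$ is not extremal.* The left side of (4.1) vanishes by Lemma 3.1(ii). The endoscopic terms vanish by Lemma 3.1(i) and Step 1.

*Step 3: $\mathbf c$ is extremal and $M=G$.* The endoscopic terms vanish for the same reason, and $N(\mathbf c)=\tau(G)$. Hence $N(\mathbf c)s_G(\mathbf c)=m_G(\mathbf c)$.

A contributing $\Pi$ has Langlands exponent $\rho_G$ at $u_0$. Its matrix coefficients therefore decay along no simple factor, and by the Howe–Moore theorem $G_{\rm der}(F_{u_0})$ acts trivially. By strong approximation, $\Pi$ is an automorphic character of $G/G_{\rm der}$, and it has multiplicity one. These characters correspond bijectively to $H^1(\mathcal W_F,Z(\widehat G))$, that is, to embeddings with $L=G$. By (4.2), the two sides of (4.3) are equal. This step includes the case of tori.

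*Step 4: $\mathbf c$ is extremal and $M\ne G$.* Since $G$ is separated, $Z(\widehat M)$ is the product of $Z(\widehat G)$ and a non-trivial $\Omega$-stable torus. The involution $\theta$ has a non-trivial fixed point on the $2$-torsion of this torus. Therefore
$$n=N(\mathbf c)/\tau(G)=|Z(\widehat M)^\Omega/Z(\widehat G)^\Omega|$$
is even.

Multiply (4.1) by $N(\mathbf c)$. The left side becomes $n\,m_G(\mathbf c)\equiv0$. All extremal $\mathbf c'$ above $\mathbf c$ have $N(\mathbf c')=N(\mathbf c)$. Step 1 and Lemma 4.1(ii) now give
$$N(\mathbf c)s_G(\mathbf c)\equiv\sum_{\kappa\ne1}\ \sum_{\mathbf c(\xi_\kappa\varphi')=\mathbf c}A_{\xi_\kappa\varphi'},$$
where $\varphi'$ runs over parameters for $H_\kappa$.

A parameter $\varphi$ for $G$ has image $\widehat L\mathcal N$, and $\xi_\kappa$ has image $\widehat H_\kappa\mathcal N$. So $\varphi$ factors through $\xi_\kappa$ exactly when $\kappa\in Z(\widehat L)$, and then uniquely. By (4.2), each $\varphi$ with system $\mathbf c$ is counted $n-1$ times. This number is odd. ∎

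## 5. Recognizing cohomological representations modulo 2

Let $G_{\mathbb R}$ be as in Theorem B, with Cartan involution $\vartheta$. Then $G_{\mathbb R}$ and $K$ are connected. Let $\mu$ be a dominant integral weight and put $\lambda=\mu+\rho$.

Each $K_{\mathbb C}$-orbit on the flag variety contains a Borel subalgebra $\mathfrak b$ containing a $\vartheta$-stable real Cartan subalgebra $\mathfrak h$. Let $\lambda_{\mathfrak b}\in\mathfrak h_{\mathbb C}^*$ be the $\mathfrak b$-dominant conjugate of $\lambda$. Choose a small regular $X\in\mathfrak h$ on which the real roots of $\mathfrak b$ are positive.

For a virtual character $\Theta$ with infinitesimal character $\lambda$, let $n_{\mathfrak b}(\Theta)$ be the coefficient of $e^{\lambda_{\mathfrak b}}$ in its Weyl numerator near $X$. We regard it as a function of the orbit of $\mathfrak b$.

Langlands parameters attach an orbit $Q(\pi)$ to each irreducible representation $\pi$ with infinitesimal character $\lambda$. The character of $\pi$ is that of its standard module, plus an integral combination of standard characters attached to orbits in the boundary of $Q(\pi)$ [V].

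**Lemma 5.1.** *The integer $n_{\mathfrak b}(\Theta_\pi)$ is $\pm1$ for $\mathfrak b\in Q(\pi)$, and it is $0$ for $\mathfrak b\notin\overline{Q(\pi)}$.*

*Proof.* It suffices to show that a standard module $\operatorname{Ind}_{MAN}^{G_{\mathbb R}}(\delta\otimes e^\nu)$, with $\delta$ in the discrete series, has coefficient $\pm1$ on its own orbit and $0$ on all others. By the induced character formula, its numerator on $\mathfrak h$ is a sum of numerators of $\delta\otimes e^\nu$ over conjugates of $\mathfrak h$ in $\mathfrak m+\mathfrak a$.

Suppose that $\mathfrak h\cap\mathfrak m$ is not compact, and let $X'$ be the component of $X$ in its split part. Then $X'$ is a non-zero positive combination of positive real coroots, so $\lambda_{\mathfrak b}(X')>0$. Since $\delta$ is tempered, this exponent does not occur.

If $\mathfrak h\cap\mathfrak m$ is compact, Harish-Chandra's formula gives exactly the $G_{\mathbb R}$-conjugates of the inducing parameter. Each has coefficient $\pm1$, because $\lambda$ is regular. ∎

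By [SR], the irreducible unitary representations with infinitesimal character $\lambda$ are the modules $A_{\mathfrak q}(\mu)$. By [VZ, §6], the orbit closure of $A_{\mathfrak q}(\mu)$ is the set of Borel subalgebras contained in a $K_{\mathbb C}$-conjugate of $\mathfrak q$, and its local system is trivial. In particular, distinct unitary representations have distinct orbits.

Let $\mathcal B_{\mathfrak q}$ be the set of Borel subalgebras contained in some $\vartheta$-stable parabolic subalgebra of the same type as $\mathfrak q$. These parabolic subalgebras form finitely many closed $K_{\mathbb C}$-orbits. Hence $\mathcal B_{\mathfrak q}$ is closed, and the orbit closure of $A_{\mathfrak q}(\mu)$ is one of its irreducible components.

**Proposition 5.2.** *Let $\Theta=\sum b(\pi)\Theta_\pi$ be a linear combination of irreducible unitary characters with infinitesimal character $\lambda$. Suppose that $n_{\mathfrak b}(\Theta)$ lies in $\mathcal O^\times$ for $\mathfrak b\in\mathcal B_{\mathfrak q}$ and in $\mathfrak m$ otherwise. Then $b(A_{\mathfrak q}(\mu))\ne0$.*

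*Proof.* Suppose first that all $b(\pi)$ lie in $\mathcal O$. If $Q(\pi)$ is maximal among the orbits with $b(\pi)\in\mathcal O^\times$, then $n_{\mathfrak b}(\Theta)$ is a unit on $Q(\pi)$, by Lemma 5.1.

Hence all orbits with unit coefficient lie in $\mathcal B_{\mathfrak q}$. The closure of one of them must contain $Q(A_{\mathfrak q}(\mu))$, where $n_{\mathfrak b}(\Theta)$ is a unit. This orbit is dense in a component of $\mathcal B_{\mathfrak q}$, so the two orbits coincide. Thus $b(A_{\mathfrak q}(\mu))$ is a unit.

If some $b(\pi)$ were not in $\mathcal O$, we could divide $\Theta$ by a coefficient of least valuation. All $n_{\mathfrak b}$ would then lie in $\mathfrak m$, contrary to the first paragraph. ∎

## 6. Proof of the main theorems

Let $\pi$ be as in Theorem B. By [VZ], $\pi=A_{\mathfrak q}(\mu)$. Let $G^*$ be the simply connected datum of $G_{\mathbb R}$, where $\theta$ is the diagram automorphism induced by $\vartheta$. The type of $\mathfrak q$ defines a standard Levi subdatum $L$, and $\mu$ is a $\theta$-fixed character of $L$. Put
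$$\varpi=2\rho-2\rho_L.$$
This character is also $\theta$-fixed, and its stabilizer in $W$ is $W_L$. Both $\mu$ and $\varpi$ define $F$-homomorphisms $L\to\mathrm U(1)$.

### 6.1. The global group

The group $G_{\mathbb R}$ is an inner form of $G^*$ at $v_0$, and the compact form is an inner form at $v_1$. By [K2, §§1–2], the obstruction to globalizing local inner forms lies in the dual of $Z(\widehat G^*_{\rm sc})^\Omega$, and $H^1(F_{w_0},G^*_{\rm ad})$ maps onto this group.

Hence there is an inner form $\mathbf G$ with these two real forms which is quasi-split at all finite places other than $w_0$. It is anisotropic over $F$ and does not depend on $\pi$.

### 6.2. The global parameter

Any character of a compact subgroup of $\mathrm U(1)(\mathbb A)$ which meets $\mathrm U(1)(F)$ trivially extends to an automorphic character. We use this for all the choices below.

Choose a unitary Hecke character of $F(i)$ which extends the quadratic character of $\mathbb A^\times$, equals $z/|z|$ at both infinite places, and is unramified above $v_2$. It extends to a homomorphism
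$$r:\mathcal W_F\to S^1\cup S^1j,\qquad j^2=-1,\quad jzj^{-1}=\bar z.$$
Let $n_G$ and $n_L$ be the Tits lifts of the longest Weyl elements. The embedding of Adams–Johnson ([AJ], [A2, §5]) is given by
$$h(z)=\varpi(z),\qquad h(zj)=\varpi(z)\,n_L^{-1}n_G .$$
All these elements are fixed by the pinned automorphism $\theta$. Hence $w\mapsto h(r(w))\rtimes w$ defines an embedding ${}^LL\to{}^LG^*$ over $F$. It sends the trivial representation to the infinitesimal character $(\rho,\rho)$.

Twist this embedding by $\beta_0\circ\mu$, where $\beta_0$ is an automorphic character of $\mathrm U(1)$ of infinity type $(1,0)$, unramified at $v_2$. The result $\varphi_0$ has infinitesimal character $(\mu+\rho,\rho)$. We include its ramified places, which are odd, in $\Sigma$. Only then do we fix $\mathcal U$ and the neighbourhoods of Section 4.

For $w\in\Sigma$, let $W(w)\subset W$ be the fixed group of the decomposition group. Choose a $W(w)$-stable open pro-$p$ subgroup $J_w\subset T(F_w)$ of small elements on which $\chi_{\varphi_0}$ is trivial. For $x\in W(w)\setminus W_L$, the image of $J_w$ under $t\mapsto\varpi(xt)\varpi(t)^{-1}$ is open in $\mathrm U(1)(F_w)$.

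Choose an automorphic character $\beta$ of $\mathrm U(1)$ which is trivial at infinity, unramified outside $\Sigma$, and non-trivial on each of these finitely many open subgroups. Let $\varphi$ be the twist of $\varphi_0$ by $\beta\circ\varpi$, and put $\mathbf c=\mathbf c(\varphi)$. By construction,
$$\chi_{\varphi,w}\circ x\ne\chi_{\varphi,w}\ \text{ on }J_w\qquad(x\in W(w)\setminus W_L). \tag{6.1}$$

For $x\notin W_L$, the infinity type at $v_1$ shows that $x\varphi_E/\varphi_E$ has infinite order, even on the ideles of $F(i)$. By Hecke's equidistribution theorem, the value of $\varphi_E$ at a prime above $u$ therefore has stabilizer $W_L$ for a set of $u\in\mathcal U$ of density one. Choose $u_0$ in this set, with Frobenius $\theta$. Then $\mathbf c$ is generic and extremal, with $M(\mathbf c)=L$.

**Lemma 6.1.** *Every parameter $\varphi'$ with system $\mathbf c$ has subdatum $xL$ and satisfies $\varphi'_E=x\varphi_E$, for some $x\in W^\theta$. It is determined by the coset $xW_L$.*

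*Proof.* By density of Frobenius elements, the closure of the image of $(\varphi_E,\varphi'_E)$ in $\widehat T\times\widehat T$ is covered by the graphs of the elements of $W$. Each of its connected components lies in one graph.

The Weyl elements arising in this way agree on the first projection of the identity component, which contains $\varpi(S^1)$. They therefore lie in a single coset $xW_L$, and $\varphi'_E=x\varphi_E$. By equivariance this coset is $\theta$-stable, so its shortest element is $\theta$-fixed. The Weyl group of the subdatum $L'$ of $\varphi'$ fixes $\varphi'_E$, so (4.2) gives $L'=xL$.

Two parameters with the same coset differ by a cocycle $b:\Omega\to Z(\widehat L')$. Their Satake parameters at $u_0$ are conjugate under an element whose image in $W$ fixes both $z$ and $\rho_{L'}$. This image is trivial, so $b(\theta)\in(1-\theta)\widehat T$.

Since $G^*$ is simply connected, $Z(\widehat L')$ is a $\theta$-stable direct factor of $\widehat T$ and is dual to a permutational torus. Hence the class of $b$ is trivial on $\mathcal W_{F(i)}$. By Lemma 1.1(i) it is trivial. ∎

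### 6.3. Non-vanishing

By Theorem 4.3 and Lemma 6.1,
$$N(\mathbf c)\,s_{G^*}(\mathbf c)\equiv\prod_{v\in\Sigma\cup\infty}B_v. \tag{6.2}$$
For $v\neq w_0$, the function $B_v$ is the local factor of $A_\varphi$. It is the same for all $\varphi'$, because $x\in W^\theta$ is defined over $F$. The function $B_{w_0}$ is the sum of the characters $\chi_{\varphi',w_0}$. We now examine the factors.

*The places in $\Sigma$.* For regular $t\in J_w$ we have
$$B_w(t)=\sum_x\chi_{\varphi,w}(xt),$$
where the $x\in W(w)$ represent distinct cosets $W_Lx$, including the trivial one. By (6.1), the mean of $B_w\chi_{\varphi,w}^{-1}$ over $J_w$ is $1$. Since $J_w$ is pro-$p$ with $p$ odd, $B_w$ takes a unit value. Thus there is a cell $C\subset\prod_wJ_w$ on which $\prod_{w\in\Sigma}B_w$ is a constant unit.

*The real places.* Let $\lambda_v$ be the dominant infinitesimal character. By Weyl's denominator formula,
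$$B_v(\exp X)\equiv\sum e^{\lambda_v(\widetilde X)}.$$
The sum is over those conjugates $\widetilde X\in\operatorname{Lie}T(\mathbb C)$ of $X$ whose $W_L$-orbit is defined over $F_v$.

At $v_1$ we take $X$ in the compact torus, so that all conjugates occur.

At $v_0$, let $X\in\mathfrak h$ as in Section 5. The conjugates $\widetilde X$ correspond to the Borel subalgebras $\mathfrak b\supset\mathfrak h$, and $\lambda(\widetilde X)=\lambda_{\mathfrak b}(X)$. Under the identification given by $\mathfrak b$, the involution $\vartheta$ becomes $x\theta$ for some $x\in W$. Complex conjugation acts on the cocharacters of $\mathfrak h$ by $-x\theta$, and on those of $T$ by $-\theta$.

The orbit $W_L\widetilde X$ is therefore real exactly when $x\in W_L$. This says that the parabolic subalgebra of type $L$ containing $\mathfrak b$ is $\vartheta$-stable. Hence
$$e^{\lambda_{\mathfrak b}}\text{ has a unit coefficient in }B_{v_0}\iff\mathfrak b\in\mathcal B_{\mathfrak q}. \tag{6.3}$$

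*Proof of Theorem B.* The elliptic torus $T$ transfers to $\mathbf G$ at $w_0$ [K2, §10]. The rational classes of the resulting embeddings form a torsor under $H^1(F_{w_0},T)$.

Define a test measure $f$ on $\mathbf G(\mathbb A)$ as follows. At $\Sigma$, take $f_C$ and average it over this torsor. Take unit elements at the other finite places, and let $f_\infty$ be arbitrary.

All non-trivial $\kappa$-orbital integrals of $f_{w_0}$ vanish. A non-trivial global $\kappa$ remains non-trivial at $w_0$, because $\widehat T^\Omega$ is finite and the dual group is adjoint. Thus only the principal datum contributes to (T2), and separating the systems gives
$$\sum_{\mathbf c(\Pi)=\mathbf c}m(\Pi)\operatorname{tr}\Pi(f)=\mathcal S^{G^*}_{\mathbf c}(f_\infty^*\otimes f_C),$$
where $f_\infty^*$ is the stable transfer of $f_\infty$.

Each $\Pi$ on the left has infinitesimal character $\rho$ at the compact place $v_1$, so it is trivial there. After multiplication by $N(\mathbf c)$, the left side is thus a linear combination $\Theta$ of the unitary characters $\Theta_{\Pi_{v_0}}$.

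By (6.2) and (6.3), $\Theta$ satisfies the hypothesis of Proposition 5.2. Hence $\Pi_{v_0}\simeq A_{\mathfrak q}(\mu)$ for some automorphic $\Pi$. ∎

*Proof of Theorem A.* Suppose first that $G_{\mathbb R}$ is as in Theorem B. For a compact open subgroup $K_f$ of the finite adelic points, the space
$$\mathbf G(F)\backslash\mathbf G(\mathbb A)/\mathbf G(F_{v_1})K_f$$
is a finite union of compact arithmetic quotients $\Gamma_j\backslash G_{\mathbb R}$. If $K_f$ is small enough, $\pi$ occurs in one of them.

In general, lift $\pi$ to the universal cover $\widetilde G_{\mathbb R}$. Non-vanishing of cohomology forces the center to act on $\pi$ as it does on a finite-dimensional representation. So $\pi$ factors through the group of Theorem B, and we obtain a lattice there.

Pull this lattice back to $\widetilde G_{\mathbb R}$. The result contains a subgroup of finite index in the center, so its image $\Gamma$ in $G_{\mathbb R}$ is a cocompact lattice. The functions realizing $\pi$ are invariant under the kernel of $\widetilde G_{\mathbb R}\to G_{\mathbb R}$. They therefore descend to $\Gamma\backslash G_{\mathbb R}$. ∎
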